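\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Hilbert's third problem for symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two compact symplectic manifolds with smooth or empty boundary, of the same dimension and volume, can be cut into finitely many manifolds with corners which are pairwise symplectomorphic, boundaries included. In particular, a ball can be cut into finitely many such pieces and reassembled into a cube by Hamiltonian diffeomorphisms. For manifolds which themselves have corners, and real analytic cuts, we find an obstruction of Dehn's type.
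\end{abstract}

\section{Introduction}

Two polygons of the same area can be cut into the same finite collection of pieces. Hilbert's third problem concerned the corresponding assertion for polyhedra. This is false: there is a second invariant, found by Dehn \cite{Dehn}, and by a theorem of Sydler there is no third \cite{Sydler}. Curved boundaries bring further obstructions, and already a disk cannot be cut along arcs and reassembled into a square \cite{DHK}. The same question can be asked in any geometry which has a volume. Symplectic manifolds have many invariants besides volume, among them the capacities which come from Gromov's nonsqueezing theorem \cite{Gromov}, and the dynamics of the characteristics on the boundary. On the other hand, it has been known since Katok \cite{Katok} that two regions of equal volume can be matched by symplectic maps, if one agrees to throw away a remainder of small positive volume.

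Here we show that nothing needs to be thrown away, and that finitely many smooth cuts suffice. The result holds in all dimensions, with no hypothesis on the cohomology class of the form or on the boundary dynamics. Our pieces will be of the following kind.

\begin{definition}
A {\em block} is a compact subset $X$ of a symplectic manifold without boundary, such that near each of its points,
$$X = \{x_1 \ge 0, \ldots, x_k \ge 0\}$$
for some $k \ge 0$ and some smooth coordinates centered at that point. These need not be Darboux coordinates. The block is {\em smooth} if always $k \le 1$. Two blocks are {\em isomorphic} if a symplectomorphism between neighborhoods carries one onto the other.
\end{definition}

Blocks may be disconnected. A compact symplectic manifold with boundary is regarded as a smooth block by attaching an open collar and extending the form.

\begin{definition}
A {\em dissection} of a compact set $X$ is a finite collection of blocks, with disjoint interiors, whose union is $X$. Blocks $X$ and $Y$ are {\em scissors congruent}, written $X \approx Y$, if there are dissections $X = \bigcup X_i$ and $Y = \bigcup Y_i$ with $X_i$ isomorphic to $Y_i$ for every $i$.
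\end{definition}

\begin{example} \label{ex: box}
By a {\em box} we mean a product of $2n$ compact intervals in the standard $\R^{2n}$. Identifying opposite faces of a box gives a symplectic torus. The box and the torus are scissors congruent, since each can be cut into $2^{2n}$ boxes of half the side lengths.
\end{example}

\begin{example}
Action-angle coordinates identify an open dense subset of a ball with the interior of a polytope. This is not a scissors congruence, because the identification is singular along the coordinate hyperplanes of $\C^n$.
\end{example}

\begin{theorem} \label{thm: main}
Two compact symplectic manifolds of the same dimension, with smooth or empty boundary, are scissors congruent if and only if they have the same volume. Any such manifold, and any product of such manifolds, is scissors congruent to a cube.
\end{theorem}

Thus, for instance, every closed symplectic manifold can be obtained from a standard torus by cutting it into finitely many manifolds with corners and gluing them back in a different way.

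The proof has four steps: (1) general position arguments in a torus allow us to subtract blocks, so that scissors congruence becomes equality in an abelian group; (2) a local motion of the boundary is the graph of a Hamiltonian, and its effect in this group is a character of the Hamiltonian group, hence by Banyaga's theorem depends only on the volume swept out; (3) Morse theory then shows that the only possible obstruction is the Euler characteristic times a single universal element; and (4) a double cover shows that this element is equal to twice itself.

\begin{remark}
The closest earlier work is Edtmair's proof of packing stability for compact symplectic four-manifolds with smooth boundary \cite{Edtmair}. He cuts such a manifold into subgraphs of Hamiltonians, uses Banyaga's theorem to break these into standard pieces, and concludes that a single ellipsoid fills all but an arbitrarily small part of the volume. The idea of applying Banyaga's theorem to subgraphs, which is our step (2), is his. In all dimensions, closed manifolds with rational symplectic class are filled by an ellipsoid, by work of Biran and Opshtein \cite{Biran, Opshtein}. These filling theorems concern embeddings of open sets, and do not assert that the maps extend to the closures. To our knowledge, Theorem \ref{thm: main} is new in every dimension $2n \ge 4$.
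\end{remark}

Let us draw some consequences. The first is an exact and finite version of Katok's lemma.

\begin{theorem} \label{thm: hamiltonian}
Let $M$ be a connected symplectic manifold without boundary. Let $X, Y \subset M$ have the same volume, each being either a compact domain with smooth boundary or a box in a Darboux chart. Then there are a dissection $X = \bigcup X_i$ and compactly supported Hamiltonian diffeomorphisms $g_i$ of $M$ such that $Y = \bigcup g_i(X_i)$ is a dissection.
\end{theorem}
\begin{proof}
Every germ of a symplectomorphism between two points of $M$ is the germ of a compactly supported Hamiltonian diffeomorphism. Indeed, since $M$ is connected we may assume the germ $g$ fixes the origin of a Darboux chart. Join it to its linear part by $s^{-1} g(sx)$, join this to the identity in the linear symplectic group, and cut off the generating Hamiltonian.

Now take the dissections given by Theorem \ref{thm: main}. Subdivide each member (Lemma \ref{lem: spheres}) so finely that, on each part, the given isomorphism agrees with such a Hamiltonian diffeomorphism.
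\end{proof}

\begin{remark}
For $M = \R^{2n}$, Laczkovich showed that translations are enough, provided the pieces may be arbitrary sets \cite{Laczkovich}. The pieces can even be taken Borel \cite{Marks-Unger}, and Jordan measurable \cite{MNP}. By \cite{DHK}, they cannot in general be manifolds with corners.
\end{remark}

\begin{corollary}
Let $\nu$ assign an element of an abelian group to each isomorphism class of $2n$-dimensional blocks, additively under dissections. Then on smooth blocks, $\nu$ is an additive function of the volume.
\end{corollary}
\begin{proof}
It is a function of the volume by Theorem \ref{thm: main}, and this function is additive because disjoint unions of smooth blocks are smooth.
\end{proof}

No continuity is assumed here. In this sense smooth symplectic manifolds have no Dehn invariant.

\begin{remark}
The pieces in Theorem \ref{thm: main} must be allowed corners. If one only cuts closed manifolds along disjoint closed hypersurfaces, then the Euler characteristic and signature are preserved \cite{KKNO}.
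\end{remark}

One may also ask about dissecting a block which has corners to begin with. A symplectic form does not measure angles in general, but we will see that it does measure the angle at certain special points of a corner. Call a block in $\R^4$ {\em analytic} if the coordinates in its definition can be taken real analytic.

\begin{theorem} \label{thm: dehn}
There is an isomorphism invariant $D(X) \in \R \otimes_\Z (\R/\pi\Z)$ of analytic blocks in $\R^4$, which is additive under dissections into analytic blocks. It vanishes on boxes and on smooth blocks, but is nonzero on a certain block diffeomorphic to the product of a square and a triangle.
\end{theorem}

Two questions remain open. The invariant $D$ is a sum which may have infinitely many terms in the absence of analyticity, and we do not know whether every block is scissors congruent to a cube when smooth cuts are allowed. Nor do we know whether, for analytic manifolds with analytic boundary, the cuts in Theorem \ref{thm: main} can be made analytic.

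\vspace{2mm} \noindent
{\bf Notation.}
Smooth means $C^\infty$. Blocks have dimension $2n \ge 2$, and $\vol X = \int_X \omega^n/n!$. The {\em strata} of a block are the submanifolds on which the integer $k$ is constant. Two blocks are {\em transverse} if their strata are pairwise transverse. In this case their local defining functions together form part of a coordinate system, so their intersection is a block.

We write $X \sqcup Y$ for the abstract disjoint union, and $X \succ Z$ if $Z$ is isomorphic to the disjoint union of the members of a dissection of $X$. The relation $\succ$ is transitive, and $X \approx Y$ means that $X \succ Z$ and $Y \succ Z$ for some $Z$. In particular,
\begin{equation} \label{eq: coarsen}
X' \succ X, \quad X \approx Y, \quad Y' \succ Y \qquad \Longrightarrow \qquad X' \approx Y'.
\end{equation}

\section{General position} \label{sec: general position}

For polytopes, scissors congruence is transitive because two dissections can be superimposed. For blocks this argument fails. Two smooth hypersurfaces can meet in an arbitrary closed set, and we cannot freely perturb a dissection of a block, since the perturbation would have to be symplectic and preserve the boundary. On a torus there is no such difficulty. In this section we reduce everything to that case, and show that scissors congruence is an equivalence relation which admits cancellation.

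We begin with a way of producing dissections.

\begin{lemma} \label{lem: spheres}
Let $X$ be a compact subset of a symplectic manifold, $\mathcal{U}$ an open cover of $X$, and $\mathcal{S}$ a finite collection of locally closed submanifolds. Then $X$ is covered by finitely many blocks with disjoint interiors, each of which lies in a member of $\mathcal{U}$ and has all its strata transverse to all members of $\mathcal{S}$.
\end{lemma}
\begin{proof}
Choose closed coordinate balls $B_1, \ldots, B_m$, each in a member of $\mathcal{U}$, whose interiors cover $X$. Add the ambient manifold to $\mathcal{S}$. By Sard's theorem we may adjust the radii, one after another, so that $\partial B_i$ is transverse to each submanifold
$$S \cap \bigcap_{j \in J} \partial B_j, \qquad S \in \mathcal{S}, \quad J \subset \{1, \ldots, i-1\}.$$
The sets $B_i \setminus \bigcup_{j<i} \Int B_j$ are the desired blocks.
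\end{proof}

\begin{corollary} \label{cor: orthants}
Suppose $X$ is compact and, near each of its points, is a union of closed coordinate orthants in some smooth chart. Then $X$ has a dissection.
\end{corollary}
\begin{proof}
Let $\mathcal{U}$ consist of finitely many such charts, and $\mathcal{S}$ of their coordinate subspaces. Intersect each block from Lemma \ref{lem: spheres} with the orthants making up $X$ in one chart containing that block.
\end{proof}

In particular, if $Y \subset \Int Z$ are blocks, then $Z \setminus \Int Y$ has a dissection, so $Z \succ Y \sqcup K$ for some block $K$.

In the rest of this section, a torus means $\R^{2n}/\ell\Z^{2n}$ for some $\ell > 0$, with the standard form.

\begin{lemma} \label{lem: overlay}
Let $T$ be a finite disjoint union of tori. If $X \sqcup T \approx Y$ and $T \succ C$, then $X \sqcup C \approx Y$. The new congruence is obtained from the old by subdividing only members which lie in $T$.
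\end{lemma}
\begin{proof}
We may take the members of all dissections to be connected. Let $Z_i$ be the members of the given congruence which lie in $T$, and let $T = \bigcup C_j$ be the dissection giving $C$. By Sard's theorem, for almost every translation $\tau$ of the components of $T$, each $\tau C_j$ is transverse to each $Z_i$. The blocks $Z_i \cap \tau C_j$ then dissect both the $Z_i$ and the $\tau C_j$, and $\tau C_j$ is isomorphic to $C_j$.
\end{proof}

The following is an adaptation of Zylev's cancellation argument for polytopes \cite{Zylev, Sah}.

\begin{lemma} \label{lem: cancel}
Let $T$ be a finite disjoint union of tori. If $X \sqcup T \approx Y \sqcup T$, then $X \approx Y$.
\end{lemma}
\begin{proof}
We have $\vol X = \vol Y$, and may assume this is positive. One torus of side $\ell$, and $m^{2n}$ tori of side $\ell/m$, can both be cut into $(2m)^{2n}$ cubes of side $\ell/2m$. Applying Lemma \ref{lem: overlay} first on one side and then on the other, and then using \eqref{eq: coarsen}, we may thus replace $T$ by a union of tori each of volume less than $\frac12 \vol X$. It is enough to cancel these one at a time, counting the others as part of $X$ and of $Y$. So assume $T$ is a single torus, and $2 \vol T < \vol X$.

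Take the members of the congruence to be connected, and let $Z_{XY}$ be the disjoint union of those which lie in $X$ and are carried into $Y$. Then
$$\vol Z_{XY} \ge \vol X - \vol T > \vol T.$$
The interior of $Z_{XY}$ therefore contains finitely many disjoint Darboux charts of total volume greater than $\vol T$. Let $C$ be the disjoint union of the cubes of a grid on $T$. If the grid is fine enough, $C$ embeds in these charts: place the cubes inside distinct cells of a slightly coarser grid. Hence $Z_{XY} \succ C \sqcup K$ for some $K$.

Apply Lemma \ref{lem: overlay} on each side to get a congruence $X \sqcup C \approx Y \sqcup C$. This does not change $Z_{XY}$. Sort the remaining members into $Z_{XC}, Z_{CY}, Z_{CC}$ according to their source and target. The two copies of $C$ give $C \succ Z_{CY} \sqcup Z_{CC}$ and $C \succ Z_{XC} \sqcup Z_{CC}$. Thus
\begin{align*}
X &\succ Z_{XY} \sqcup Z_{XC} \succ K \sqcup C \sqcup Z_{XC} \succ K \sqcup Z_{CY} \sqcup Z_{CC} \sqcup Z_{XC}, \\
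Y &\succ Z_{XY} \sqcup Z_{CY} \succ K \sqcup C \sqcup Z_{CY} \succ K \sqcup Z_{XC} \sqcup Z_{CC} \sqcup Z_{CY}. \qedhere
\end{align*}
\end{proof}

\begin{proposition} \label{prop: monoid}
Scissors congruence is an equivalence relation. If $X \sqcup W \approx Y \sqcup W$ for some block $W$, then $X \approx Y$.
\end{proposition}
\begin{proof}
For transitivity, it suffices by \eqref{eq: coarsen} to show that $Y \succ Y_1$ and $Y \succ Y_2$ imply $Y_1 \approx Y_2$. Apply Lemma \ref{lem: spheres} to a cover of $Y$ by Darboux charts, with $\mathcal{S}$ consisting of the strata of $Y$ and of the members of the two dissections. Intersecting with the resulting blocks gives $Y \succ Y'$ and $Y_i \succ Y_i'$, where $Y' \succ Y_i'$ and $Y'$ is a disjoint union of blocks in $\R^{2n}$.

Embed $Y'$ in a large torus $T$, so that $T \succ Y' \sqcup K \succ Y_i' \sqcup K$ for some $K$. In particular $T \approx Y_2' \sqcup K$, and Lemma \ref{lem: overlay} gives $Y_1' \sqcup K \approx Y_2' \sqcup K$. Adding $Y'$ to both sides and using \eqref{eq: coarsen}, we find $Y_1' \sqcup T \approx Y_2' \sqcup T$. By Lemma \ref{lem: cancel}, $Y_1' \approx Y_2'$, and so $Y_1 \approx Y_2$.

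For the second assertion, the same construction gives $K$ such that $W \sqcup K$ is scissors congruent to a torus. Add $K$ to both sides, and use transitivity and Lemma \ref{lem: cancel}.
\end{proof}

\begin{definition}
We write $\cP$ for the group completion of the monoid of scissors congruence classes of $2n$-dimensional blocks under disjoint union, and $[X] \in \cP$ for the class of $X$.
\end{definition}

A dissection $X = \bigcup X_i$ gives $[X] = \sum [X_i]$, and volume defines a homomorphism $\vol: \cP \to \R$. Since a cancellative commutative monoid embeds in its group completion, we have:

\begin{corollary} \label{cor: group}
$X \approx Y$ if and only if $[X] = [Y]$.
\end{corollary}

\section{Moving the boundary}

In this section we show that when a smooth block moves by a smooth isotopy, the change in its class is determined by the change in its volume. The isotopy is not required to be symplectic.

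\subsection{Differences of domains}

By a {\em domain} we mean a closed, possibly noncompact, codimension zero submanifold with smooth boundary in a symplectic manifold. Suppose two domains $X, X'$ coincide outside a compact set $S$. Choose a block $C$ whose interior contains $S$ and whose strata are transverse to $\partial X$, hence also to $\partial X'$. By Sard's theorem there is such a $C$ in any neighborhood of $S$. We set
$$\Delta(X, X') := [X' \cap C] - [X \cap C] \in \cP.$$

\begin{lemma} \label{lem: excision}
The element $\Delta(X,X')$ does not depend on $C$. Moreover:
\begin{enumerate}
\item It depends only on a neighborhood of $S$, together with its intersections with $X$ and $X'$, up to symplectomorphism.
\item $\Delta(X, X'') = \Delta(X, X') + \Delta(X', X'')$.
\item If $X$ is compact, then $\Delta(X, X') = [X'] - [X]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two choices of $C$ contain a third in their interiors, so it is enough to compare $C$ with $C' \subset \Int C$. The sets $(X \cap C) \setminus \Int C'$ and $(X' \cap C) \setminus \Int C'$ are equal. By transversality this set is locally a union of orthants, so it has a dissection by Corollary \ref{cor: orthants}, and its contributions to the two terms cancel. Assertion (1) follows by taking $C$ small, and (2) and (3) by taking $C$ large.
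\end{proof}

\subsection{Recollections on the Calabi homomorphism}

Let $m \ge 1$, and let $\omega_0$ be the standard form on $\R^{2m}$. A function $H \in C_c^\infty(\R^{2m} \times \R)$ determines vector fields $V_t$ by $\omega_0(V_t, \cdot) = d H(\cdot, t)$. We write $\varphi_H^t$ for their flow, normalized to be the identity for $t \ll 0$. It is independent of $t$ for $t \gg 0$.

Let $G$ be the universal cover of the group of compactly supported Hamiltonian diffeomorphisms of $\R^{2m}$. Each element of $G$ is represented by some path $\varphi_H^t$. Two functions $H_0, H_1$ represent the same element if and only if they are joined by a smooth family $H_s$, supported in a fixed compact set, for which the final map $\varphi_{H_s}^{+\infty}$ is independent of $s$. The product in $G$ is represented by the sum of two functions, after translating one of them far enough in $t$. The formula
$$\Cal(H) = \int_{\R^{2m} \times \R} H \, \frac{\omega_0^m}{m!} \, dt$$
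defines a surjective homomorphism $\Cal: G \to \R$.

\begin{theorem}[\protect{\cite[Thm. II.6.2]{Banyaga}, see also \cite[Ch. 4]{Banyaga-book}}] \label{thm: banyaga}
The kernel of $\Cal: G \to \R$ is perfect. In particular, every homomorphism from $G$ to an abelian group factors through $\Cal$.
\end{theorem}

\subsection{Subgraphs}

We use coordinates $(z,t,E) \in \R^{2n-2} \times \R \times \R$, with symplectic form $\omega_0 + dE \wedge dt$. For a compactly supported smooth function $H(z,t)$, put
$$\langle H \rangle := \Delta(\{E \le 0\}, \{E \le H\}) \in \cP.$$

\begin{proposition} \label{prop: calabi}
There is a homomorphism $c: \R \to \cP$ such that $\langle H \rangle = c(\int H)$ for all $H$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem: excision}, $\langle H \rangle$ is unchanged by translating $H$ in $t$, and if $H, H'$ have disjoint supports then
\begin{equation} \label{eq: additive}
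\langle H + H' \rangle = \langle H \rangle + \Delta(\{E \le H\}, \{E \le H + H'\}) = \langle H \rangle + \langle H' \rangle.
\end{equation}
Note also that $\langle H_0 \rangle = \langle H_1 \rangle$ whenever a compactly supported symplectomorphism carries $\{E \le H_0\}$ to $\{E \le H_1\}$, as one sees by taking $C$ to contain its support.

Suppose first $n = 1$, and $\int H_0 = \int H_1$. The shears $(t,E) \mapsto (t, E + s(H_1 - H_0)(t))$ are generated by a compactly supported primitive of $H_1 - H_0$. Cutting off this Hamiltonian for large $|E|$, we find $\langle H_0 \rangle = \langle H_1 \rangle$. So $\langle H \rangle$ is a function of $\int H$, and this function is additive by \eqref{eq: additive}.

Now let $n \ge 2$. We claim that $\langle H \rangle$ depends only on the element of $G$ represented by $H$. The argument is a standard one, for which compare \cite{Lalonde-McDuff, Edtmair}. Consider
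$$\Phi_H(z,t,E) = \big(\varphi_H^t(z), \, t, \, E + K(z,t) \big), \qquad K(z,t) = H(\varphi_H^t(z), t).$$
We have $\Phi_H^* \omega_0 = \omega_0 + dt \wedge dK$ and $\Phi_H^*(dE \wedge dt) = dE \wedge dt + dK \wedge dt$. Thus $\Phi_H$ is a symplectomorphism, and it carries $\{E \le 0\}$ to $\{E \le H\}$.

Let $H_s$ be a family with support in a fixed compact set and with fixed final map. Then $\Phi_{H_s} \circ \Phi_{H_0}^{-1}$ is a symplectic isotopy of $\R^{2n}$ carrying $\{E \le H_0\}$ to $\{E \le H_s\}$. It is the identity on the region where $(z,t)$ lies outside a large ball. This region is connected, so the isotopy is generated by a Hamiltonian which vanishes there. Multiply this Hamiltonian by a compactly supported function of $E$ which is $1$ for $|E| \le 1 + \max_s \|H_s\|_\infty$. The new isotopy is compactly supported and moves the graph of $H_0$ just as before. Hence $\langle H_0 \rangle = \langle H_1 \rangle$, as claimed.

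By \eqref{eq: additive}, the resulting map $G \to \cP$ is a homomorphism. We conclude by Theorem \ref{thm: banyaga}.
\end{proof}

\begin{definition}
The {\em defect} is the homomorphism $e: \cP \to \cP$ given by $e(\xi) = \xi - c(\vol \xi)$. For a block $X$ we write $e(X) := e([X])$.
\end{definition}

Since $\vol \langle H \rangle = \int H$, Proposition \ref{prop: calabi} says that $e(\langle H \rangle) = 0$.

\begin{proposition} \label{prop: isotopy}
If $X_s$ is a smooth isotopy of compact domains in a symplectic manifold, then $e(X_s)$ is independent of $s$.
\end{proposition}
\begin{proof}
It is enough to show that $e$ is locally constant. Fix a compact domain $X$ and a tubular neighborhood $\partial X \times (-1,1)$. For a function $u$ on $\partial X$, let $X^u$ be the domain obtained by moving the boundary to the graph of $u$. We must show $e(X^u) = e(X)$ when $u$ is smooth and $C^1$-small.

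A function with nonzero differential is locally one of a system of Darboux coordinates. So $\partial X$ is covered by finitely many relatively compact open Darboux boxes $U_1, \ldots, U_m$, near each of which $X = \{E \le 0\}$. Take a subordinate partition of unity $\rho_1, \ldots, \rho_m$ on $\partial X$, and put $u_k = (\rho_1 + \cdots + \rho_k) u$, so that $u_0 = 0$ and $u_m = u$.

If $u$ is $C^1$-small, then $X^{u_{k-1}}$ and $X^{u_k}$ coincide outside a compact subset of $U_k$. Inside $U_k$ they are subgraphs $\{E \le H\}$ and $\{E \le H'\}$, where $H = H'$ outside a compact subset of the base of $U_k$. Let $\chi(z,t)$ be compactly supported in this base, and equal to $1$ near that subset. By Lemma \ref{lem: excision},
$$[X^{u_k}] - [X^{u_{k-1}}] = \Delta(\{E \le \chi H\}, \{E \le \chi H'\}) = \langle \chi H' \rangle - \langle \chi H \rangle.$$
The right hand side has defect zero. Now sum over $k$.
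\end{proof}

\section{Vanishing of the defect}

By Proposition \ref{prop: isotopy}, all domains in $\R^{2n}$ which are isotopic to a round ball have the same defect. We denote it $\beta \in \cP$. In this section we express the defect of any smooth block in terms of $\beta$, and then show $\beta = 0$.

\subsection{Critical points}

The next argument follows the pattern by which the Euler characteristic appears in the cutting and pasting of smooth manifolds \cite{KKNO}.

\begin{proposition} \label{prop: euler}
For any smooth block $X$, we have $e(X) = \chi(X) \beta$, where $\chi(X)$ is the Euler characteristic.
\end{proposition}
\begin{proof}
Consider a Morse function $f$ on a symplectic manifold, with compact sublevel sets and distinct critical values. By Proposition \ref{prop: isotopy}, $e(\{f \le v\})$ changes only when $v$ crosses a critical value. Write $J(f,p)$ for the jump at the value of the critical point $p$.

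We first show that $J(f,p)$ depends only on the germ of $f - f(p)$ at $p$, up to symplectomorphism. Put $v = f(p)$. Choose a function $\rho$ which is $1$ near $p$ and is supported in a small neighborhood containing no other critical point. Choose $\delta > 0$ so small that $f + s \rho$ has the same critical points as $f$ for $|s| \le \delta$. For small $\eta > 0$ and either sign, the sets
$$\{f \pm s \delta \rho \le v \mp (1-s) \eta\}, \qquad 0 \le s \le 1,$$
are sublevel sets at regular values, and so form an isotopy. By Proposition \ref{prop: isotopy} and Lemma \ref{lem: excision} (3),
$$J(f,p) = e\big( \Delta(\{f + \delta \rho \le v\}, \{f - \delta \rho \le v\}) \big).$$
As the support of $\rho$ may be taken arbitrarily small, the assertion follows from Lemma \ref{lem: excision} (1).

Next we show, by induction on the index $k$ of $p$, that $J(f,p) = (-1)^k \beta$. If $k = 0$, the sublevel set acquires a new component which is a small convex body in a Darboux chart, so the jump is $\beta$.

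Let $k \ge 1$. Creating a cancelling pair of critical points in the function $|x|^2$ gives a Morse function $g$ on $\R^{2n}$, equal to $|x|^2$ outside a compact set, with exactly three critical points. They have indices $0, k-1, k$, and we may take their values to be distinct. Call the last one $q$. Using a Darboux chart, regard the germ of $f$ at $p$ as a germ on $\R^{2n}$. By the Morse lemma there is a germ of a diffeomorphism $\psi$, with $\psi(p) = q$, such that
$$g \circ \psi - g(q) = f - f(p).$$
Reflecting a Morse coordinate if necessary, we may assume $\psi$ preserves orientation. It then extends to a compactly supported diffeomorphism of $\R^{2n}$. The large sublevel sets of $g \circ \psi$ are round balls, so its three jumps add up to $\beta$. By the inductive hypothesis and the previous paragraphs, this reads
$$\beta + (-1)^{k-1} \beta + J(f,p) = \beta,$$
which completes the induction.

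Finally, $X$ is a regular sublevel set of such a Morse function on a neighborhood of $X$. Summing the jumps gives the result.
\end{proof}

\begin{corollary} \label{cor: box}
Boxes have defect zero.
\end{corollary}
\begin{proof}
By Example \ref{ex: box}, a box has the same class as a torus, whose Euler characteristic is zero.
\end{proof}

\subsection{Squaring the ball}

We will obtain balls by rounding the corners of blocks whose defect is known, and then compare different ways of doing so.

\begin{lemma} \label{lem: disk}
If $n = 1$, then $\beta = 0$.
\end{lemma}
\begin{proof}
Fix a triangle and a square. Both have defect zero by Corollary \ref{cor: box}, since a triangle can be cut and reassembled into a rectangle using rotations and translations. Near each of the seven vertices, choose an affine map of determinant one identifying the polygon with the quadrant $[0,\infty)^2$. Take $r$ so small that the copies of $Q = [0,r]^2$ at the vertices lie in the polygons and are disjoint. Let $Q^\circ$ be obtained from $Q$ by a convex rounding of the corner at the origin, performed in a small neighborhood of that corner.

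Replacing one copy of $Q$ by $Q^\circ$ changes the defect by $\kappa = e(Q^\circ) - e(Q)$. Doing this at all vertices turns each polygon into a convex domain with smooth boundary. Hence $\beta = 3\kappa$ and $\beta = 4\kappa$, so $\kappa = \beta = 0$.
\end{proof}

\begin{proposition} \label{prop: ball}
In every dimension, $\beta = 0$.
\end{proposition}
\begin{proof}
We use induction on $n$, starting from Lemma \ref{lem: disk}. Let $n \ge 2$. On $\C^{n-1} \times \C$, with coordinates $(z,w)$, put $a = \pi |z|^2$ and $b = \pi |w|^2$. For a region $\Omega$ in the $(a,b)$ plane, write $U(\Omega) \subset \C^n$ for its preimage. The map $(a,b)$ is proper, and is a submersion where $a, b > 0$. So $U(\Omega)$ is a block whenever $\Omega$ is a compact surface with corners in the open quadrant.

Let $h(a,b) = (a, b/2)$. We claim that for such $\Omega$,
\begin{equation} \label{eq: double}
[U(\Omega)] = 2 \, [U(h\Omega)].
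\end{equation}
Indeed, let $\theta \in \R/\Z$ be the argument of $w$ divided by $2\pi$, so that the area form is $db \wedge d\theta$. The map
$$(z, b, \theta) \mapsto (z, b/2, 2\theta)$$
is a symplectic double cover $U(\Omega) \to U(h\Omega)$. Cut $U(\Omega)$ into four blocks along $\theta \in \frac14\Z$, and $U(h\Omega)$ into two along $\theta \in \frac12\Z$. Each of the latter is the isomorphic image of two of the former. This proves \eqref{eq: double}.

Now consider
$$X = U([0,2] \times [0,2]), \qquad Y = U([0,2] \times [0,1]).$$
Each is the product of a $(2n-2)$-ball and a disk. By the inductive hypothesis and Corollaries \ref{cor: box} and \ref{cor: group}, each factor is scissors congruent to a box. Taking products of the dissections, we see that $X$ and $Y$ are scissors congruent to boxes. Thus $e(X) = e(Y) = 0$.

Let $Q = [1,2]^2$, and let $Q^\circ$ be obtained from $Q$ by a convex rounding in a small neighborhood of the corner $(2,2)$. We have a dissection
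$$X = U([0,1] \times [0,2]) \, \cup \, U([1,2] \times [0,1]) \, \cup \, U(Q).$$
Replacing $U(Q)$ by $U(Q^\circ)$ gives a compact domain whose boundary is smooth and transverse to the radial vector field. It is isotopic to a round ball, so
$$\beta = e(U(Q^\circ)) - e(U(Q)).$$
Applying $h$ to all the planar regions and arguing in the same way for $Y$ gives
$$\beta = e(U(hQ^\circ)) - e(U(hQ)).$$
By \eqref{eq: double}, $\beta = 2\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Scissors congruent blocks have the same volume. Conversely, Propositions \ref{prop: euler} and \ref{prop: ball} give $[X] = c(\vol X)$ for every smooth block $X$, and Corollary \ref{cor: box} gives the same formula for boxes. By Corollary \ref{cor: group}, any two such blocks of equal volume are scissors congruent. Finally, a product of smooth blocks is scissors congruent to a product of cubes. This is a box, and hence is scissors congruent to a cube.
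\end{proof}

\section{Angles}

In this section we prove Theorem \ref{thm: dehn}. All blocks are analytic and lie in $\R^4$.

\begin{definition}
Let $\Sigma$ be a germ of a nonsingular analytic surface at $x \in \R^4$, and write $\omega|_\Sigma = f \sigma$ with $\sigma$ an analytic area form. We say $(x, \Sigma)$ is {\em elliptic} if $f(x) = 0$, $df(x) = 0$, and the Hessian of $f$ at $x$ is definite.
\end{definition}

In this case the Hessian is well defined up to a scalar, so it gives a conformal structure on $T_x \Sigma$. This plane is Lagrangian, so $\omega$ identifies the normal plane $\R^4 / T_x\Sigma$ with its dual. We can therefore measure angles in both the tangent and the normal plane.

Suppose $X = \{x_1 \ge 0, \ldots, x_k \ge 0\}$ in analytic coordinates centered at $x$. An {\em elliptic corner} of $X$ is an elliptic pair $(x,\Sigma)$ in which $\Sigma$ is one of the germs $\{x_i = x_j = 0\}$, for $i < j \le k$. It has two angles. We write $\alpha \in (0, 2\pi]$ for the angle of the tangent cone to $X \cap \Sigma$ in $T_x\Sigma$, and $\theta \in (0,\pi)$ for the angle of the wedge $\{dx_i \ge 0, \, dx_j \ge 0\}$ in the normal plane.

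There are only finitely many elliptic corners. Indeed, $X$ is covered by finitely many charts, $x$ is an isolated zero of $f$, and the isolated points of a real analytic set are locally finite. We define
$$D(X) := \sum_{\text{elliptic corners}} \alpha \otimes \theta \; \in \; \R \otimes_\Z (\R/\pi\Z).$$
This depends only on the faces of $X$ and the restriction of $\omega$ to $X$, so it is an isomorphism invariant.

\begin{proposition} \label{prop: additive}
For a dissection $X = \bigcup X_i$ into analytic blocks, $D(X) = \sum D(X_i)$.
\end{proposition}
\begin{proof}
Fix an elliptic pair $(x,\Sigma)$, and let $Z$ range over $X$ and the $X_i$. For a ray $v$ in $T_x\Sigma$, let $\theta_Z(v)$ be the normal angle of $Z$ at $(x,\Sigma)$, if this is an elliptic corner of $Z$ and $v$ lies in the tangent cone to $Z \cap \Sigma$. Otherwise put $\theta_Z(v) = 0$.

Consider the defining functions at $x$ of those $Z$ which contain $x$. Each one either vanishes identically on $\Sigma$, or has on $\Sigma$ a nonzero leading homogeneous term. Exclude the finitely many rays on which one of these leading terms vanishes. For any other $v$, let $y$ approach $x$ along a curve in $\Sigma$ which leaves $x$ in the direction $v$. The only defining functions vanishing at $y$ are then those vanishing on all of $\Sigma$, and each $Z$ has at most two of these.

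Thus, if $y \in Z$, the tangent cone of $Z$ at $y$ is the preimage of a region in the normal plane to $\Sigma$, which is the whole plane, a half plane, or a wedge. The last case occurs exactly when $\theta_Z(v) \ne 0$, and then the angle of the wedge tends to $\theta_Z(v)$ as $y \to x$, in any continuous extension of the conformal structure. The tangent cones of the $X_i$ at $y$ have disjoint interiors and fill that of $X$. Passing to the limit,
$$\theta_X(v) \equiv \sum_i \theta_{X_i}(v) \pmod \pi.$$
The excluded rays divide the circle of directions into arcs, on each of which all terms are constant. Tensor with the lengths of the arcs, and sum over the arcs and over $(x,\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: dehn}]
We have checked invariance and additivity. A smooth block has no corners, and on each two-dimensional face of a box the form $\omega$ is constant, so $D$ vanishes in both cases.

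For the example, use coordinates $(q,p) \in \R^2 \times \R^2$ with $\omega = dp_1 \wedge dq_1 + dp_2 \wedge dq_2$. Choose nonzero vectors $u, w \in \R^2$ making an angle $\theta$ with $\theta/\pi$ irrational. Put $A(q) = (0, \, q_1^3/3 + q_1 q_2^2)$, and
$$X = \{(q,p) \; : \; q \in [-r,r]^2, \; p \in \conv(A(q), u, w)\}.$$
For small $r$, this is the image of the product of a square and a triangle under an analytic diffeomorphism. We go through its two-dimensional faces.

The triangles over the vertices of the square, and the squares $p = u$ and $p = w$, are Lagrangian. On the face corresponding to an edge of the square and an edge of the triangle, use as coordinates the nonconstant $q_i$ and the affine parameter $s$ along the edge of the triangle. The form is then $(\partial p_i / \partial s) \, ds \wedge dq_i$, whose coefficient is independent of $s$. So none of these faces contributes an elliptic corner.

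On the remaining face $p = A(q)$, the form is $(q_1^2 + q_2^2) \, dq_1 \wedge dq_2$. There is exactly one elliptic corner, at the origin, and the conformal structures there are the standard ones in $q$ and in $p$. Hence $D(X) = 2\pi \otimes \theta$. This is nonzero, because $\theta$ has infinite order in $\R/\pi\Z$.
\end{proof}

\end{document}
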